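\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\Hb}{\overline H}
\newcommand{\ee}{\mathfrak e}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Arnold diffusion along the $1:1$ mean motion resonance\\ in the planetary $3$-Body Problem}
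\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the planetary $3$-Body Problem two light bodies revolve around a star. If their total mass $\mu$ vanishes, the system is integrable. For small $\mu>0$, KAM theory provides many stable motions close to the circular ones, and it is expected that Arnold diffusion takes place in between.

We prove that it does, in the planar problem and along the $1:1$ mean motion resonance, for every ratio between the planetary masses and every small enough $\mu$. We construct bounded, nearly circular motions whose eccentricities drift by an amount independent of $\mu$. The result includes the Restricted Planar Elliptic $3$-Body Problem, with an eccentricity of the planet which is small but fixed as $\mu\to0$.

We also determine the diffusion time. It lies between $e^{(A-\eta)/\sqrt\mu}$ and $e^{(A+\eta)/\sqrt\mu}$, where $\eta$ tends to zero with the eccentricities and $A\approx0.1777$ is the constant found by Baldom\'a, Giralt and Guardia in the splitting of the invariant manifolds of the Lagrange point $L_3$.

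The drift is a sum of exponentially small jumps. We compute them from a collision between the planets which occurs in complex time. All nondegeneracy conditions are verified by hand.
\end{abstract}

\tableofcontents

\section{Introduction}

The planar $3$-Body Problem describes three point masses which move in a plane under their mutual attraction. In the planetary regime one of them, the star, has mass $1$, and the two planets have masses
\[
m_1=\nu_1\mu,\qquad m_2=\nu_2\mu,\qquad \nu_1+\nu_2=1,\qquad 0\le\nu_2\le\tfrac12,\qquad 0<\mu\ll1.
\]
Put $\nu=\nu_1\nu_2$ and $k_j=1+m_j$. Let $k_jq_j\in\R^2$ be the position of planet $j$ relative to the star, and $m_jp_j/k_j$ its barycentric momentum. The motion is Hamiltonian for the form $\sum\nu_j\,dq_j\wedge dp_j$ and
\begin{equation}\label{eq:H}
H=\sum_{j=1,2}\frac{\nu_j}{k_j}\Big(\frac{|p_j|^2}2-\frac1{|q_j|}\Big)+\mu\nu R,
\qquad
R=\frac{p_1\cdot p_2}{k_1k_2}-\frac1{|k_1q_1-k_2q_2|}.
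\end{equation}
The equations of motion are analytic at $\nu_2=0$, where they become those of the Restricted Planar Elliptic $3$-Body Problem (RPE3BP).

We denote by $a_j=L_j^2$, $e_j$, $\lambda_j$ and $\varpi_j$ the semimajor axis, eccentricity, mean longitude and longitude of the pericenter of $(q_j,p_j)$. We use Poincar\'e's complex eccentricities
\[
z_j=\Big(2L_j\big(1-\sqrt{1-e_j^2}\big)\Big)^{1/2}e^{i\varpi_j},
\]
which are close to $e_je^{i\varpi_j}$ when $a_j\approx1$ and $e_j$ is small.

For $\mu=0$ the ellipses do not move. For small $\mu$, a set of positive measure of nearly circular motions is quasiperiodic \cite{Arn63,Fej04}, and well separated semimajor axes are stable for exponentially long times \cite{Nie96}. Quasiperiodic motions also exist in the $1:1$ resonance $a_1\approx a_2$ \cite{NPR20}. Arnold \cite{Arn64} conjectured that the instability mechanism of his celebrated example is nevertheless present in the $3$-Body Problem.

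Baldom\'a, Giralt and Guardia \cite{BGG1,BGG2} studied the $1:1$ resonance in the restricted circular problem. They obtained an asymptotic formula, of order $\mu^{1/3}e^{-A/\sqrt\mu}$, for the distance between the stable and unstable manifolds of $L_3$. Here
\begin{equation}\label{eq:A}
A=\int_0^{\frac{\sqrt2-1}2}\frac2{1-x}\sqrt{\frac{x}{3(x+1)(1-4x-4x^2)}}\,dx\approx0.177744.
\end{equation}
Later they found horseshoes exponentially close to these manifolds \cite{BGG3}. The circular problem has too few degrees of freedom for Arnold diffusion. The introduction of \cite{BGG2} proposes, as the goal behind that work, to prove diffusion along this resonance in the RPE3BP, in the full planar problem or in the spatial restricted problem. We do so for the first two models.

\subsection{Diffusion along the $1:1$ resonance}

Near $a_1=a_2=1$, the conservation of energy and angular momentum essentially fixes the \emph{angular momentum deficit} $\nu_1|z_1|^2+\nu_2|z_2|^2=\eps^2$. Modulo a common rotation, the pairs $(z_1,z_2)$ with this deficit form a sphere if $\nu_2>0$ and a plane if $\nu_2=0$. On the sphere, $\nu|z_1+z_2|^2/\eps^2\in[0,1]$ is a height function. Its zero corresponds to Euler's collinear solution with the star in the middle, which is the continuation of $L_3$. We consider the region
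\[
\mathcal Z=\big\{(z_1,z_2):\ \nu_1|z_1|^2+\nu_2|z_2|^2=\eps^2,\ \ b_0\le|z_1+z_2|\le b\big\}.
\]

\begin{theorem}\label{thm:main}
For every $\eta\in(0,\frac12)$ there is $e_*>0$ with the following property. Fix $\nu_2\in[0,\frac12]$ and numbers $\eps,b,b_0$ such that
\begin{equation}\label{eq:param}
0<\eps\le b\le e_*,\qquad \nu b^2\le(1-\eta)\eps^2,\qquad 0<b_0\le b/2.
\end{equation}
Then there are $\mu_0,C>0$ such that, for every $\mu\in(0,\mu_0)$, the $3$-Body Problem has a solution, defined for all positive times, which satisfies:
\begin{enumerate}
\item At all times $|a_j-1|\le C\sqrt\mu$, the angular momentum deficit is within $C\mu$ of $\eps^2$, and the distance between the planets exceeds $\frac13$.
\item In every time interval of length $e^{(A+\eta)/\sqrt\mu}$, the pair $(z_1,z_2)$ passes within $C\sqrt\mu$ of every point of $\mathcal Z$, up to a common rotation.
\item Every passage between $|z_1+z_2|\le b_0$ and $|z_1+z_2|\ge b$ lasts at least $e^{(A-\eta)/\sqrt\mu}$.
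\end{enumerate}
\end{theorem}

For $\nu_2>0$ and $\eps$ small, $\mathcal Z$ can cover any fraction less than one of the sphere. The lower bound in the third item holds for all motions near the separatrix that we follow (Theorem \ref{thm:scaled}). Two special cases are the following.

\begin{corollary}[Restricted problem]
There is $e_*>0$ such that, for every eccentricity $e_1\in(0,e_*/2]$ of the planet and every $\mu<\mu_0(e_1)$, the RPE3BP has an orbit with semimajor axis $1+\OO(\sqrt\mu)$ whose eccentricity passes infinitely often from $\OO(\sqrt\mu)$ to more than $e_*/2$ and back.
\end{corollary}

\begin{corollary}[Two planets]
Fix $\nu_2\in(0,\frac12)$ and $\eps>0$ small enough. For all small $\mu$ there is a bounded motion, with angular momentum deficit $\eps^2+\OO(\mu)$, along which the two planets take turns, infinitely often, in having eccentricity $\OO(\sqrt\mu)$.
\end{corollary}

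For the first corollary take $\nu_2=0$, $b=e_*$ and $b_0=\eps/2$. For the second take $\eta=\nu_2$, $b=\eps/\sqrt{\nu_2}$ and $b_0=\eps/2$.

\begin{remark}
The quantity which drifts is the averaged energy $H_0$ in \eqref{eq:H0}. Every finite order resonant normal form preserves it up to $\OO(\sqrt\mu)$. Thus the drift is invisible to secular theory, including the adiabatic chaos of Wisdom and Neishtadt \cite{Wis85,Nei87}. We do not obtain a drift of the semimajor axes, we do not treat inclinations, and we do not compute $e_*$ or $\mu_0$.
\end{remark}

\paragraph{Earlier results on diffusion in Celestial Mechanics.}
The closest work is that of F\'ejoz, Guardia, Kaloshin and Rold\'an \cite{FGKR16} on the $3:1$ and $1:7$ resonances of the RPE3BP, recently refined to a stochastic description in \cite{GKMR26}. There $\mu\approx10^{-3}$ is fixed, the eccentricity of the planet tends to zero, and the nondegeneracy hypotheses are checked numerically. Capi\'nski and Gidea gave computer assisted proofs of diffusion near $L_1$ for the Neptune--Triton mass ratio, in the RPE3BP \cite{CG23} and in the full problem with a very light third body \cite{CG25}. In all these works the limit system is already chaotic.

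The analytic proofs for the RPE3BP in \cite{DKRS19,GPS23} use nearly parabolic orbits, which make long excursions away from the star. Clarke, F\'ejoz and Guardia \cite{CFG25} proved diffusion in the planetary problem with four bodies in space, widely separated orbits and a large mutual inclination. Their drift is secular and takes polynomial time.

In Theorem \ref{thm:main} there are three bodies, the orbits are nearly circular, and the only parameter which tends to zero is $\mu$. The limit system is therefore a pair of Kepler problems without any hyperbolicity. Unlike in Arnold's example, there is no second parameter which could be taken exponentially small. We know of no earlier proof of diffusion in this regime.

\subsection{The strategy to prove Theorem \ref{thm:main}}

The problem has three time scales: the revolution of the planets (time $1$), the libration of $\lambda_2-\lambda_1$ (time $\mu^{-1/2}$) and the precession of the ellipses (time $\mu^{-1}$). The proof has the following steps.
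\begin{enumerate}[label=\Alph*.]
\item We reduce the system to a rapidly forced pendulum-like equation coupled to a slow planar variable $\zeta$. For frozen $\zeta$, the averaged equation has a saddle and a separatrix.
\item We verify that the slow motion of the saddles has twist, and that it splits the separatrices of the averaged system transversally.
\item Near the saddles we average up to an error much smaller than $e^{-A/\sqrt\mu}$. This defines an almost conserved energy.
\item We continue the separatrix to complex time. When the two ellipses cross, its first singularity is a collision with nonzero relative velocity, where the averaged potential is logarithmic.
\item We compute the jump of the energy along one excursion near the separatrix. Since the singularity is only logarithmic, the jump is given by an explicit series and no Stokes constant appears.
\item We concatenate excursions, choosing the waiting times so that all jumps have the desired sign.
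\end{enumerate}

Several of these ideas have a history. Step B uses the Melnikov theory of slowly varying systems \cite{Rob83}, and the quadratic part of our potential is that of Robutel and Pousse \cite{RP13}. Step C is Neishtadt's iteration \cite{Nei84} on shrinking domains. Step D starts from the circular case in \cite{BGG1} and uses Hill's approximation of coorbital motion (see \cite{Nam99}). Step E rests on Lazutkin's idea of exploiting periodicity in a complex strip \cite{Laz05,FS90}; see \cite{GS12} for perturbations which have singularities of their own. Step F is a quantitative form of the usual combination of inner dynamics and homoclinic excursions \cite{DLS00,GT17}.

Section \ref{sec:form} contains Steps A and B and restates Theorem \ref{thm:main} in the new variables. Section \ref{sec:proof} states the results of Steps C and E and carries out Step F. Sections \ref{sec:complex} and \ref{sec:collision} deal with Steps D and E. The computations for Steps B and C are in Appendices \ref{app:pot} and \ref{app:nf}.

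\section{A singular formulation of the problem}\label{sec:form}

Assume first that $\nu_2>0$, and introduce
\begin{align*}
\sigma&=\lambda_2-\lambda_1,& I&=L_2-L_1,& z&=z_1+z_2=\zeta e^{i\varpi},\\
\ell&=\nu_1\lambda_1+\nu_2\lambda_2-\varpi,& L&=\nu_1L_1+\nu_2L_2,& w&=\nu_1z_1-\nu_2z_2=\rho e^{i\varpi},
\end{align*}
with $\rho>0$ and $\sigma\in(0,2\pi)$. We identify $\zeta=\zeta_1+i\zeta_2$ with a point of $\R^2$; later $\zeta_1$ and $\zeta_2$ are complexified separately. The angular momentum is $\mathcal M=L-\frac12(\rho^2+\nu|\zeta|^2)$ and the symplectic form is
\[
d\ell\wedge dL+d\varpi\wedge d\mathcal M+\nu\,(d\sigma\wedge dI+d\zeta_1\wedge d\zeta_2).
\]
The angle $\varpi$ is cyclic. We fix $\mathcal M=1-\eps^2/2$ and $H=-\sum\nu_j/(2k_j)$, and we write $L=1-\nu K$. Up to a rotation,
\begin{equation}\label{eq:back}
\begin{gathered}
L_1=1-\nu_2(I+\nu_1K),\qquad L_2=1+\nu_1(I-\nu_2K),\\
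z_1=\rho+\nu_2\zeta,\qquad z_2=-\rho+\nu_1\zeta,\qquad \rho^2=\eps^2-\nu|\zeta|^2-2\nu K.
\end{gathered}
\end{equation}
After division by $\nu$, the energy relation reads
\begin{equation}\label{eq:K}
(I-\nu_2K)\frac{1+L_2}{2k_2L_2^2}-(I+\nu_1K)\frac{1+L_1}{2k_1L_1^2}+\mu R=0 .
\end{equation}
Away from collisions it has the solution $K=-\frac32I^2+\mu R|_{I=K=\mu=0}+\OO(|I|^3+\mu|I|+\mu^2)$. By isoenergetic reduction, $K(\sigma,I,\zeta,\ell)$ is the Hamiltonian of the motion, with $\ell$ as time, for the form $d\sigma\wedge dI+d\zeta_1\wedge d\zeta_2$. The change of variables and both systems of equations are analytic at $\nu_2=0$. Hence the same statement holds for the RPE3BP, where $L_1=1$ and $|z_1|=\eps$.

We now scale
\[
\de=2\pi\sqrt{3\mu},\qquad I=-\frac{\de\La}{6\pi},\qquad \ell=\frac{2\pi t}\de-\pi,\qquad \HH=-\frac K\mu .
\]
With $X=(\sigma,\La,\zeta)$ and $\nabla^\perp=(-\partial_{\zeta_2},\partial_{\zeta_1})$, the equations become
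\begin{equation}\label{eq:sys}
\dot\sigma=\partial_\La\HH,\qquad\dot\La=-\partial_\sigma\HH,\qquad\dot\zeta=\frac\de{6\pi}\nabla^\perp\HH .
\end{equation}
They are $\de$-periodic in $t$, and their Liouville form is $\Theta=\La\,d\sigma+\frac{6\pi}\de\zeta_1d\zeta_2$. The time average of $\HH$ is $H_0+\OO(\de)$, where
\begin{equation}\label{eq:H0}
H_0=\frac{\La^2}2+U(\sigma,\zeta),\qquad U=\Big\langle\frac1{|q_1-q_2|}-p_1\cdot p_2\Big\rangle .
\end{equation}
The bracket is the average over $\ell$ of two Kepler motions, given by \eqref{eq:back} with $I=K=0$. On compact sets without collisions, the map $P$ from time $0$ to time $\de$ satisfies
\begin{equation}\label{eq:P}
P(X)=X+\Big(\de\La+\OO(\de^2),\ -\de\,\partial_\sigma U+\OO(\de^2),\ \frac{\de^2}{6\pi}\nabla^\perp U+\OO(\de^3)\Big).
\end{equation}

For circular orbits the potential is $U_0(\sigma)=\frac1{2\sin(\sigma/2)}-\cos\sigma$. It has a nondegenerate maximum $\frac32$ at $\sigma=\pi$. The separatrix on the side $\sigma<\pi$ turns at $2\sin(\sigma/2)=\sqrt2-1$. This picture persists for small eccentricities. Assume \eqref{eq:param} and let
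\[
D=\{|\zeta|\le(1+\eta/4)b\},
\]
on which $\rho^2\ge\eta\eps^2/2$. For $\zeta\in D$, the function $U(\cdot,\zeta)$ has a nondegenerate maximum $E(\zeta)$ at a point $\sigma_e(\zeta)$ close to $\pi$. The \emph{frozen system} $\ddot\sigma=-\partial_\sigma U$, $\dot\zeta=0$ has a homoclinic solution
\[
\gamma_\zeta(t)=(\sigma_h(t,\zeta),\dot\sigma_h(t,\zeta),\zeta),\qquad \sigma_h<\sigma_e,\qquad\dot\sigma_h(0,\zeta)=0.
\]
The area $S(\zeta)$ which it encloses satisfies
\begin{equation}\label{eq:S}
\nabla S(\zeta)=-\int_\R\big(\nabla_\zeta U(\sigma_h(t,\zeta),\zeta)-\nabla E(\zeta)\big)\,dt .
\end{equation}
Put $h_-=\frac32-\frac7{16}(1+\eta/8)^2b^2$ and $h_+=\frac32-\frac7{64}b_0^2$. The next result is proved in Appendix \ref{app:pot}.

\begin{proposition}\label{prop:pot}
There is $C_0=C_0(\eta)$ such that, if $e_*$ is small enough, the following holds for $h$ in a neighborhood of $[h_-,h_+]$.
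\begin{enumerate}
\item $E=\frac32-\frac7{16}|\zeta|^2(1+\OO(e_*^2))$ on $D$. The sets $\{E=h\}$ are regular closed curves inside $D$, and $\mathcal A=\{h_-\le E\le h_+\}$ contains $\{b_0\le|\zeta|\le b\}$.
\item The period $\Pi_0(h)$ of the equation $\zeta'=\frac1{6\pi}\nabla^\perp E$ on $\{E=h\}$ satisfies $\Pi_0'(h)\neq0$.
\item The restriction of $S$ to $\{E=h\}$ has a nondegenerate critical point $\zeta_c(h)$, which depends continuously on $h$. At this point $|z_1|+|z_2|<C_0|z_2-z_1|$ and $\Im(z_2-z_1)\ge0$.
\end{enumerate}
\end{proposition}

Let $\Gamma$ be the closure of $\{\gamma_\zeta(t):\zeta\in\mathcal A,\ t\in\R\}$, and set
\[
A_0=\sqrt3A,\qquad \ee=e^{-2\pi A_0/\de}=e^{-A/\sqrt\mu},\qquad\vt=\eta/10 .
\]
From now on $\de$ is small enough. Constants never depend on $\de$. Unless we say otherwise, they may depend on $\eta,\nu_2,\eps,b,b_0$. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

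\begin{theorem}\label{thm:scaled}
If $e_*=e_*(\eta)$ is small enough, then:
\begin{enumerate}
\item System \eqref{eq:sys} has a solution $X(t)$, $t\ge0$, which stays at distance $\OO(\de)$ from $\Gamma$. In every time interval of length $\ee^{-1-2\vt}$, its component $\zeta(t)$ passes at distance $\OO(\de)$ from every point of $\mathcal A$.
\item There is a neighborhood $\mathcal U$ of $\Gamma$, independent of $\de$, such that every solution which stays in $\mathcal U$ for $t_1\le t\le t_2$ satisfies
\[
|H_0(X(t_2))-H_0(X(t_1))|\le C\de+C(t_2-t_1)\,\ee^{1-\vt}.
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

Take the solution given by Theorem \ref{thm:scaled}. Along it $I=\OO(\sqrt\mu)$, $K=\OO(\mu)$ and $|q_1-q_2|\ge\sqrt2-1-\OO(e_*)-\OO(\de)$. With \eqref{eq:back}, this gives the first item. The physical time is $(1+\OO(\de))\,t/\sqrt{3\mu}$ and $2\vt A<\eta$. So the second item follows from \eqref{eq:back} and Proposition \ref{prop:pot}(1). Finally, $H_0=E(\zeta)+\OO(\de)$ along the solution, and the values of $E$ on $\{|\zeta|\le b_0\}$ and on $D\cap\{|\zeta|\ge b\}$ differ by at least a positive constant. Theorem \ref{thm:scaled}(2) then gives the third item. \qed

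\section{Proof of Theorem \ref{thm:scaled}}\label{sec:proof}

\subsection{The dynamics near the saddles}

Let $\NN_r$ be the complex $r$-neighborhood of $\{(\sigma_e(\zeta),0,\zeta):\zeta\in D\}$.

\begin{proposition}\label{prop:nf}
For some $r>0$ there is a canonical change of variables $\Psi_t$ on $\NN_{2r}$, real-analytic in $X$ and $\de$-periodic in $t$, which transforms $\HH$ into
\[
\Hb(X)+\OO(\ee^{10}),\qquad \Hb=H_0+\OO(\de).
\]
It moves $(\sigma,\La)$ by $\OO(\de)$ and $\zeta$ by $\OO(\de^2)$.
\end{proposition}

This is proved in Appendix \ref{app:nf}. Near the saddles we always use the new variables, and we denote the flow of $\Hb$ by $\Phi^s$. Thus, on $\NN_r$,
\begin{equation}\label{eq:Pt}
\widetilde P:=\Psi_0^{-1}P\Psi_0=\Phi^\de+\OO(\ee^{10}).
\end{equation}

The vector field of $\Hb$ is the frozen one plus $\de$ times a field which is bounded in every $C^k$ norm. The frozen field has a compact normally hyperbolic manifold of equilibria. We can therefore use Fenichel's normal form \cite{Fen79,Jon95}, whose constants depend only on these bounds. It provides real coordinates $(u,v,y)$ near the saddles over a neighborhood of $\mathcal A$, in which $\Phi$ is the flow of
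\begin{equation}\label{eq:fen}
\dot u=\lambda^{\rm u}u,\qquad\dot v=-\lambda^{\rm s}v,\qquad\dot y=\de\big(g(y)+uv\,g_1\big).
\end{equation}
Here $\lambda^{\rm u},\lambda^{\rm s},g_1$ are functions of $(u,v,y)$, uniformly bounded in $C^3$, and $\lambda^{\rm u},\lambda^{\rm s}\ge\lambda_0>0$. The coordinates are $\OO(\de)$-close in $C^3$ to coordinates independent of $\de$. Moreover $y=\zeta+\OO(\de)$, with equality $y=\zeta$ on $\{u=v=0\}$. We work in a box $|u|,|v|\le r_1$, with $r_1$ small and fixed.

Let $h(y)=\Hb(0,0,y)=E(y)+\OO(\de)$. Orbits in $\{uv=0\}$ are asymptotic to $\{u=v=0\}$ and preserve both $\Hb$ and $h(y)$. Since the saddle is nondegenerate, it follows that
\begin{equation}\label{eq:Hb}
\Hb=h(y)+uv\,\Upsilon(u,v,y),\qquad|\Upsilon|\asymp1 .
\end{equation}
We use $h$ and an angle $\theta\in\R/\Z$ as coordinates for $y$, so that on $\{uv=0\}$
\[
\dot h=0,\qquad\dot\theta=\omega(h)=\de/\Pi(h),\qquad\Pi=\Pi_0+\OO(\de)\ \text{ in }C^1 .
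\]

\subsection{The jump of the energy along an excursion}

Fix $T_0$ so large that $\gamma_\zeta(t)\in\NN_{r/2}$ for $|\Re t|\ge T_0-2$, $|\Im t|\le2A_0$. We also require that $|u|,|v|\le r_1/3$ at those of these points which are real. Let $N=\lceil T_0/\de\rceil$ and $T=N\de$. For $X$ close to a point $\gamma_\zeta(-T)$, define the \emph{excursion map}, its conjugates and the \emph{jump} by
\[
G=\Psi_0^{-1}P^{2N}\Psi_0,\qquad G_s=\Phi^{-s}G\,\Phi^s,\qquad J=\Hb\circ G-\Hb .
\]
By \eqref{eq:P}, $G$ is $\OO(\de)$-close to the frozen flow at time $2T_0$, together with its derivatives.

\begin{proposition}\label{prop:upper}
There is a real neighborhood $\mathcal V$ of $\{\gamma_\zeta(-T_0):\zeta\in D\}$ such that, for $X\in\mathcal V$ and $|s|\le2\de$, the difference $G_s(X)-G(X)$ and its first derivatives in $(X,s)$ are $\OO(\ee^{1-\vt})$. Moreover,
\[
|J|+|\nabla J|=\OO(\ee^{1-\vt}),\qquad\frac1\de\int_0^\de J(\Phi^sX)\,ds=\OO(\ee^{2-2\vt}).
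\]
\end{proposition}

\begin{theorem}\label{thm:jump}
There is a compact neighborhood $\mathcal C$ of the curve $\zeta_c([h_-,h_+])$ with the following property. Let $\zeta^0\in\mathcal C$ and let $X$ be a real point at distance $\OO(\de)$ from $\gamma_{\zeta^0}(-T)$. Then there are real numbers $\mathsf a$ and $\phi$ such that
\[
J(\Phi^sX)=\mathsf a\cos\Big(\frac{2\pi s}\de+\phi\Big)+\OO(\ee^{2-2\vt})\quad\text{for }|s|\le2\de,
\qquad \ee^{1+\vt}\le\mathsf a\le\ee^{1-\vt}.
\]
\end{theorem}

These results are proved in Sections \ref{sec:upper} and \ref{sec:collision}. Next we locate the homoclinic orbits. Let $Z(y)=(u_0(y),0,y)$, where $u_0(y)$ is the $u$-coordinate of $\gamma_y(-T_0)$ for $\de=0$.

\begin{lemma}\label{lem:hom}
For $h$ near $[h_-,h_+]$, the $u$-coordinate of $G(Z(h,\theta))$ vanishes at a point $(h,\theta_*(h))=\zeta_c(h)+o(1)$. Its $\theta$-derivative has modulus $\asymp\de$ in a fixed neighborhood of this point.
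\end{lemma}

\begin{proof}
Write $G(Z(y))=(u',v',y')$. Then $|v'|\asymp1$, and $u'/\de$ is bounded in $C^2$ because $u'=0$ for the frozen flow. The backward $\Phi$-orbits of $Z(y)$ and $(0,0,y)$ approach each other at a uniform exponential rate. Subtracting their equations for $\zeta$ and using dominated convergence, we find
\[
\zeta(Z(y))-y=\frac\de{6\pi}\int_{-\infty}^{-T}\big(\nabla^\perp U(\gamma_y(t))-\nabla^\perp E(y)\big)dt+o(\de).
\]
In the same way, $y'-\zeta(G(Z(y)))$ is given by the integral over $[T,\infty)$. By \eqref{eq:P} and Proposition \ref{prop:nf}, the map $G$ changes $\zeta$ by $\frac\de{6\pi}\int_{-T}^T\nabla^\perp U(\gamma_y)\,dt+\OO(\de^2)$. Adding the three terms and using \eqref{eq:S},
\[
y'-y=\frac\de{6\pi}\big(2T\,\nabla^\perp E-\nabla^\perp S\big)+o(\de).
\]
By \eqref{eq:Hb} and Proposition \ref{prop:upper},
\[
u'v'\,\Upsilon=h(y)-h(y')+J=\frac\de{6\pi}\nabla E\cdot\nabla^\perp S+o(\de).
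\]
So $u'/\de$ converges uniformly, and hence in $C^1$, to a nonvanishing multiple of the derivative of $S$ along the level curves of $E$. Now apply Proposition \ref{prop:pot}(3).
\end{proof}

\subsection{Arcs transverse to the stable manifold}

We follow short curves of initial conditions under the true flow. A \emph{transverse arc} is a $C^1$ graph $u\mapsto(v,y)$ over $|u|\le\de^4$, considered at a time in $\de\Z$, with $|v|\le r_1/2$ and slope at most $\de^{-3}$. Its \emph{base point} is the value of $y=(h,\theta)$ at $u=0$. In the next two lemmas $h$ lies in a small neighborhood of $[h_-,h_+]$.

\begin{lemma}\label{lem:wait}
Take a transverse arc with base point $(h,\theta)$, and a time $t_1\in\de\Z$ with $\de^{-2}\le t_1\le\ee^{-2}$. Then a subarc stays in the box during the time $t_1$, and along its orbits
\[
uv=\OO(\ee^{10}),\qquad y(t)=(h,\theta+\omega(h)t)+\OO(\ee^5).
\]
Its image at time $t_1$ is a graph over $|u|<r_1$ which is $\OO(\ee^5)$-close in $C^1$ to the line $\{v=0,\ y=(h,\theta+\omega(h)t_1)\}$.
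\end{lemma}

\begin{proof}
The true equations are \eqref{eq:fen} up to terms which are $\OO(\ee^{10})$ in $C^1$. Up to time $t_1$ the variable $h$ changes by $\OO(\de)$ at most, so the orbits can only leave the box through $u=\pm r_1$, and they do so transversally. The two ends of the arc leave through opposite faces before time $t_1$. By continuity, some open subarc stays in the box and its image joins these faces. Along its orbits
\[
|u|\le r_1e^{-\lambda_0(t_1-t)}+C\ee^{10},\qquad|v|\le r_1e^{-\lambda_0t}+C\ee^{10}.
\]
Since $e^{-\lambda_0t_1/2}\ll\ee^{11}$, both $uv$ and $u(0)$ are $\OO(\ee^{10})$. Hence the error in $h$ is $\OO((t_1+\de^{-3})\ee^{10})$, and the error in $\theta$ is at most $Ct_1$ times larger.

Let $m$ be the slope of a tangent vector, that is, the norm of its $(v,y)$-part divided by that of its $u$-part. For $r_1$ small, the variational equations give
\[
\dot m\le-\tfrac34\lambda_0m+C(|v|+\ee^{10})+C(|u|+\ee^{10})m^2 .
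\]
As long as $C(|u|+\ee^{10})m\le\lambda_0/4$, this implies $m\le C\de^{-3}e^{-\lambda_0t/2}+C\ee^{10}$. In turn, this bound gives $(|u|+\ee^{10})m=o(1)$. So it holds up to $t_1$, and $m(t_1)=\OO(\ee^{10})$.
\end{proof}

\begin{lemma}\label{lem:exc}
Suppose in Lemma \ref{lem:wait} that $\theta+\omega(h)t_1\equiv\theta_*(h)+\omega(h)s_0\pmod1$, with $0\le s_0<\de$. Then the image under $G$ of the final graph contains a transverse arc. Its base point has energy
\[
h'=h+\mathsf a\big(\cos(2\pi s_0/\de+\phi)+o(1)\big),
\]
where $\mathsf a\in[\ee^{1+\vt},\ee^{1-\vt}]$ and $\phi$ depend only on $h$ and $\de$.
\end{lemma}

\begin{proof}
Put $Z_s=Z(h,\theta_*+\omega(s_0-s))$. The points $\Phi^sZ_s$, $|s-s_0|\le\de$, parametrize a piece of the line in Lemma \ref{lem:wait} with speed $\asymp1$. Their images under $G$ are $\Phi^sG_s(Z_s)$. By Proposition \ref{prop:upper} and Lemma \ref{lem:hom}, the $u$-coordinate of $G_s(Z_s)$ is $\OO(\ee^{1-\vt})$ at $s_0$, and its $s$-derivative has modulus $\asymp\de\omega\asymp\de^2$. The map $\Phi^s$ multiplies $u$ by a factor $1+\OO(\de)$ with bounded derivatives.

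The same two estimates therefore hold for $u$ on the image of the graph, where $v$ and $y$ have bounded derivatives. So this image contains a transverse arc. Its point with $u=0$ is $G(X')$, where
\[
X'=\Phi^{s_0}Z(h,\theta_*)+\OO(\de^{-2}\ee^{1-\vt}),\qquad\Hb(X')=h+\OO(\ee^5).
\]
By \eqref{eq:Hb} and the bound for $\nabla J$,
\[
h'=\Hb(X')+J(X')=h+J(\Phi^{s_0}Z(h,\theta_*))+\OO(\de^{-2}\ee^{2-2\vt}).
\]
Apply Theorem \ref{thm:jump} with $\zeta^0=(h,\theta_*)$ and $X=Z(h,\theta_*)$. The errors are $o(\mathsf a)$ because $2-2\vt>1+\vt$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:scaled}}

Let $\Omega(h)=1/(\de\,\omega(h))=\Pi(h)/\de^2$. By Proposition \ref{prop:pot}(2), $|\Omega'|\asymp\de^{-2}$. Let $\mathsf d(h)\le\frac1{200}$ be the distance from $\Omega(h)$ to the fractions with denominator at most $100$. We call $h$ \emph{nonresonant} if $\mathsf d(h)\ge\ee^{1+\vt}$.

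\paragraph{One step.} Take a transverse arc whose base point $(h,\theta)$ has nonresonant energy. For each large integer $k$ there is exactly one $s_0\in[0,\de)$ such that $t_1=(\theta_*-\theta+k)/\omega+s_0$ lies in $\de\Z$. It satisfies
\[
s_0/\de\equiv-(\theta_*-\theta+k)\,\Omega(h)\pmod1 .
\]
By Dirichlet's theorem there are coprime $p,q$ with $1\le q\le\lceil1/\mathsf d(h)\rceil$ and $|q\Omega-p|<\mathsf d(h)$. Necessarily $q>100$. Thus, for any $q$ consecutive values of $k$, the numbers $s_0/\de$ come within $\frac1{100}$ of every point of $\R/\Z$. We use the values of $k$ that start at $\lceil\de^{-2}\rceil$. Then
\begin{equation}\label{eq:t1}
\de^{-2}\le t_1\le C\de^{-1}\big(\de^{-2}+1/\mathsf d(h)\big)\le\ee^{-2}.
\end{equation}

Choose a sign. By Lemmas \ref{lem:wait} and \ref{lem:exc}, we can reach a transverse arc with $\pm(h'-h)/\mathsf a\in[0.9,1.1]$, and also one with $\pm(h'-h)/\mathsf a\in[0.4,0.6]$. The two values of $\Omega(h')$ differ by more than $2\ee^{1+\vt}$, and by $o(1)$. Hence at least one of the two new energies is nonresonant, and the step can be repeated.

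\paragraph{The diffusing orbit.} Start from any transverse arc with nonresonant energy close to $h_-$. Increase the energy until it passes $h_+$, then decrease it until it passes $h_-$, and so on. The successive arcs pull back to nested compact subarcs of the first one. Let $X(t)$ be the orbit of a common point, starting after its first excursion.

The excursions stay at distance $\OO(\de)$ from $\Gamma$ by \eqref{eq:P}. So do the passages through the box: there $uv=\OO(\ee^{10})$ and, up to $\OO(\ee^{10})$, $u$ and $v$ keep the signs they have on $\Gamma$. In each passage $y$ makes a full turn around its level curve. Consecutive levels are exponentially close and $\zeta=y+\OO(\de)$. Hence $\zeta$ is $\OO(\de)$-dense in $\mathcal A$ during each sweep of $[h_-,h_+]$.

A sweep has $\OO(\ee^{-1-\vt})$ steps. Its values $\Omega(h_j)$ are monotone and at least $\ee^{1+\vt}$ apart, and they pass $\OO(\de^{-2})$ fractions with denominator at most $100$. Therefore
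\[
\sum_j\frac1{\mathsf d(h_j)}\le C\de^{-2}\ee^{-1-\vt}\log(1/\ee).
\]
By \eqref{eq:t1}, a sweep lasts at most $C\de^{-4}\ee^{-1-\vt}\le\frac12\ee^{-1-2\vt}$. This proves the first statement.

\paragraph{The speed limit.} If $\mathcal U$ is small, an orbit segment in $\mathcal U$ splits into three kinds of pieces. There are stays in $\NN_r$, where $\frac d{dt}\Hb=\OO(\ee^{10})$. There are excursions of length $2T$, which start in $\mathcal V$ at times in $\de\Z$ and change $\Hb$ by $\OO(\ee^{1-\vt})$. Finally there are at most two incomplete excursions, which change $H_0$ by $\OO(\de)$. Since $\Hb=H_0+\OO(\de)$, the second statement follows. \qed

\section{The separatrix in complex time}\label{sec:complex}

The only result on complex singularities that we borrow is the following one. In the sources, the angle is $\pi-\sigma$ and the time is $t/\sqrt3$.

\begin{theorem}[{\cite[Theorem 2.2]{BGG1}, \cite[Theorem 3.1]{BGG2}}]
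There is $c>0$ such that the separatrix $\sigma_h^0$ of the potential $U_0$ extends analytically to $\{|\Im t|<A_0+c|\Re t|\}$. Near $\pm iA_0$ it is $\OO(|t\mp iA_0|^{2/3})$.
\end{theorem}

By conservation of energy, $\sigma^0_h$ avoids the poles $2\pi\Z$ of $U_0$. Let $0<t_0\le\vt A_0/4$. It will be fixed in Lemma \ref{lem:sep} and depends only on $\eta$. Put $t_0'=\min(c,1)t_0/2$, and let $\mathcal S$ be the strip $|\Im t|\le A_0+t_0'$ without the two squares $|\Re t|<t_0$, $|\Im t\mp A_0|<t_0$. Choose a compact neighborhood $\KK\subset\mathbb C\setminus2\pi\Z$ of the closure of $\sigma_h^0(\mathcal S)$.

Let $\Delta^2=(q_1-q_2)\cdot(q_1-q_2)$, continued analytically. If $e_*$ is small, then
\[
\Delta^2=4\sin^2(\sigma/2)\,(1+\OO(e_*))\qquad\text{for }\sigma\in\KK,\ |\Im\ell|\le1 .
\]
So $U$ and $P$ are analytic for $\sigma\in\KK$ and bounded $\La$, and \eqref{eq:P} holds there. For $\zeta\in D$, the function $\sigma_h(\cdot,\zeta)$ is analytic on $\mathcal S$ and takes values in the interior of $\KK$. This follows from continuous dependence on parameters, together with the local stable and unstable manifold theorem for large $|\Re t|$.

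\subsection{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

\begin{lemma}\label{lem:per}
Let $5\de\le B\le1$ and $Y\asymp1$. Let $F$ be analytic and $\OO(1)$ on $\{|\Re s|\le B,\ |\Im s|\le Y\}$, with $F(s+\de)-F(s)=\OO(\ee^9)$. Then, for $|\Re s|\le3\de$ and $|\Im s|\le\de$,
\[
F(s)=F^0+e^{-2\pi Y/\de}\big(F^+e^{-2\pi is/\de}+F^-e^{2\pi is/\de}\big)+\OO\big(e^{-4\pi Y/\de}+\ee^8\big).
\]
Here $F^0$ is a constant and $F^\pm=\frac1\de\int F(t\pm iY)e^{\pm2\pi it/\de}dt$, over any interval of length $\de$ in $[-B,B]$.
\end{lemma}

\begin{proof}
Write $F(s)=\frac1{2i\de}\oint F(s')\cot\frac{\pi(s'-s)}\de\,ds'$ along the boundary of the rectangle $|\Re(s'-s)|\le\de/2$, $|\Im s'|\le Y$. The vertical sides cancel up to $\OO(\ee^9/\de)$. On the horizontal sides, expand the cotangent in powers of $e^{\pm2\pi i(s'-s)/\de}$. Moving the intervals of integration costs $\OO(\ee^9/\de)$.
\end{proof}

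Let $Y=(1-\vt/2)A_0$, $|\Re s|\le1$ and $|\Im s|\le Y$. Let $X$ lie in a small fixed complex neighborhood of $\gamma_\zeta(-T_0)$. By \eqref{eq:P} and Gronwall's lemma, the iterates of $\Psi_0\Phi^sX$ follow $\gamma_\zeta$ along a horizontal line in $\mathcal S$. Hence $G_s(X)$ is analytic and bounded. By \eqref{eq:Pt}, $\Phi^{s+\de}X=\widetilde P\Phi^sX'$ with $X'=X+\OO(\ee^{10})$. Since $G$ commutes with $\widetilde P$,
\begin{equation}\label{eq:comm}
G\,\Phi^{s+\de}X=\Phi^\de G\,\Phi^sX'+\OO(\ee^{10}).
\end{equation}
So $G_{s+\de}=G_s+\OO(\ee^{10})$. By Lemma \ref{lem:per} and Cauchy estimates, $G_s-G$ and its first derivatives are $\OO(\de^{-1}\ee^{1-\vt/2})$ for $|s|\le2\de$.

Let $V_{\Hb}$ be the vector field of $\Hb$. As $G$ is symplectic, the Hamiltonian vector field of $J$ is
\[
DG^{-1}\,V_{\Hb}\circ G-V_{\Hb}=-DG^{-1}\,\partial_sG_s|_{s=0}.
\]
The coefficients of $d\Theta$ are $\OO(1/\de)$. Therefore $\nabla J=\OO(\ee^{1-\vt})$.

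For the average we use the Poincar\'e--Cartan invariant. In the variables of Proposition \ref{prop:nf}, consider the loop $(X,t)$, $t\in\R/\de\Z$, with $X$ real and fixed. The flow at time $2T$ maps it to a loop $(\widehat X(t),t)$, where $\widehat X(t)=G_{-t}(X)+\OO(\ee^{10})$ in $C^1$ for $-\de\le t\le0$. The forms $\Theta-\HH\,dt$ in the old and in the new variables differ by a closed form near the saddles, and the two loops are homotopic there. Hence
\[
-\de\,\Hb(X)=\oint_{\widehat X}\Theta-\int_0^\de\Hb(G_s(X))\,ds+\OO(\ee^{10}).
\]
The closed curve $\widehat X$ has length $\OO(\ee^{1-\vt/2})$, so $\oint\Theta=\OO(\de^{-1}\ee^{2-\vt})$. Since $\Hb(G_sX)-\Hb(X)=J(\Phi^sX)$, the bound for the average follows. With the bound for $\nabla J$, it gives the bound for $J$. \qed

\subsection{The potential near the collision}

Choose $\mathcal C$ so small that, on it, $|z_1|+|z_2|\le C_0|z_2-z_1|$ and $\arg(z_2-z_1)\in[-0.1,\pi+0.1]$. Fix $\zeta^0\in\mathcal C$ and put $d=|z_2-z_1|=\OO(e_*)$. In the rest of this section, constants depend only on $\eta$.

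We factor $\Delta^2=F_+F_-$. For real variables, $F_+=-ie^{-i\ell}(q_2-q_1)$ in complex notation, and $F_-$ is its conjugate. A Kepler motion with $a=1$ and mean anomaly $M$ is $q=e^{i\lambda}(1-|z|\cos M+2i|z|\sin M)+\OO(|z|^2)$. With $\varphi'=\ell-\arg(z_2-z_1)+\pi/2$, this gives
\[
F_\pm=\sigma-d\,(2\cos\varphi'\mp i\sin\varphi')+\OO\big((|\sigma|+d)^2\big).
\]
By the implicit function theorem, $F_\pm$ have a nondegenerate real common zero $(\sigma_*,\ell_*)$, with $\sigma_*=2d+\OO(d^2)$ and $\varphi'=\OO(d)$. In particular $|\ell_*|\le1.7$. This zero is a collision. In the variables $x=\sigma-\sigma_*$ and $\varphi=\ell-\ell_*$,
\begin{equation}\label{eq:F}
F_\pm=x-d\,\Xi(\mp\varphi)+\OO\big((d+|x|)(|x|+d|\varphi|)\big),\qquad\Xi(\varphi)=2\cos\varphi+i\sin\varphi-2 .
\end{equation}

To continue $U$ around the collision, we deform the interval $-\pi\le\ell\le\pi$. Let $\chi$ be a smooth odd function supported in $[-1,1]$, with $\chi'(0)>0$ and $0\le\chi\le\frac12$ on $[0,1]$. Let $\mathcal P_\pm$ be the paths $\varphi=\varphi_1\pm i\chi(\varphi_1)$, where $-\pi-\ell_*\le\varphi_1\le\pi-\ell_*$. Consider the sectors
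\[
\Sigma_\pm=\{0<|x|<x_0,\ -\alpha<\pm\arg x<\tfrac\pi2+\alpha\},\qquad\Sigma=\Sigma_+\cup\Sigma_- .
\]

\begin{lemma}\label{lem:hill}
If $\alpha$, then $x_0$, and then $e_*$ are chosen small enough, then
\begin{equation}\label{eq:low}
|F_+|\asymp|F_-|\asymp|x|+d|\varphi|\qquad\text{for }x\in\Sigma_\pm,\ \varphi\in\mathcal P_\pm .
\end{equation}
Integration along these paths continues $U$ analytically to $\sigma_*+\Sigma$, in agreement with its definition on $\KK$. There,
\[
\frac{C^{-1}}{d+|x|}\le|U-E|\le\frac C{|x|},
\]
and $\arg(U-E)\in[-\arg x-\alpha,\alpha]$ whenever $\arg x\ge0$.
\end{lemma}

\begin{proof}
The path $\mathcal P_+$ lies on a curve which is symmetric under $\varphi\mapsto-\varphi$. On this curve,
\[
\Xi=\cos\varphi_1\,(2\cosh\chi-\sinh\chi)-2+i\sin\varphi_1\,(\cosh\chi-2\sinh\chi).
\]
So $\Im\Xi\le-c|\varphi|$ for $-1\le\varphi_1\le0$, and $\Re\Xi\le-c|\varphi|$ for the other $\varphi_1\in[-5,5]$. Thus $|\Xi|\asymp|\varphi|$, and $\Xi$ lies in a closed cone which meets the closed first quadrant only at $0$. With \eqref{eq:F}, this gives \eqref{eq:low} on $\Sigma_+$. The case of $\Sigma_-$ is conjugate.

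If $\chi$ is multiplied by any number in $[-1,1]$, we still have $|\Im\Xi|\ge c|\varphi|$ for $|\varphi_1|\le1$. So, for $|\arg x|<\alpha$, estimate \eqref{eq:low} holds on all paths between $\mathcal P_-$ and $\mathcal P_+$. The definitions of $U$ therefore agree, by Cauchy's theorem.

Let $U_{\rm H}(\hat x)$ be the average of $[(\hat x-\Xi(\varphi))(\hat x-\Xi(-\varphi))]^{-1/2}$. For $\hat x>0$, the substitution $\tan\frac\varphi2=\sqrt{\frac{\hat x}{\hat x+4}}\tan\frac\psi2$ gives
\[
U_{\rm H}(\hat x)=\frac1{2\pi}\int_{-\pi}^\pi\frac{d\psi}{\sqrt{(\hat x+2-c_\psi)(\hat x+2+c_\psi)}},\qquad c_\psi=\sqrt{4-\sin^2\psi}\le2 .
\]
This formula extends analytically. If $0\le\arg\hat x<\frac\pi2+\alpha$, the integrand has its argument in $[-\arg\hat x,0]$, and then so does $U_{\rm H}$. It also follows that $|U_{\rm H}|$ is comparable to the integral of the modulus, which is $\asymp\log(1+1/|\hat x|)$. The integral of $(|\hat x|+|\varphi|)^{-1}$ along $\mathcal P_\pm$ has the same size. The terms $p_1\cdot p_2$ and $E$ are bounded. Hence \eqref{eq:F} and \eqref{eq:low} give
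\[
U-E=d^{-1}U_{\rm H}(x/d)\,\big(1+\OO(d+|x|)\big),
\]
which implies the remaining statements.
\end{proof}

\subsection{Analytic continuation up to the collision}

\begin{lemma}\label{lem:sep}
If $t_0$ and then $e_*$ are small enough, there is $A_1=A_1(\zeta^0)$, with $|A_1-A_0|<t_0'$, such that $\gamma_{\zeta^0}$ extends analytically to a neighborhood of $\{0\le\Im t\le A_1\}\setminus\{iA_1\}$. There $\sigma_h$ lies in the interior of $\KK$ or in $\sigma_*+\Sigma$. As $t\to iA_1$ in this strip, $x=\sigma_h-\sigma_*$ tends to $0$, with $|\arg x|\le\frac{\pi+\alpha}2$ and $\dot x=i\sqrt{2(U-E)}$.
\end{lemma}

\begin{proof}
We have $U>E$ between $\sigma_*$ and the turning point $\sigma_h(0)$. This follows from Lemma \ref{lem:hill} near $\sigma_*$, and by comparison with $U_0$ elsewhere. So $\sigma_h$ is real and decreasing along the positive imaginary axis. It reaches $\sigma_*$ at $iA_1$, where
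\[
A_1=\int_{\sigma_*}^{\sigma_h(0)}\frac{d\sigma}{\sqrt{2(U-E)}}.
\]
The integrand is uniformly bounded near $\sigma_*$. Hence $A_1\to A_0$ as $e_*\to0$.

It remains to treat the square around $iA_0$. Since $\sigma_h$ is even and real, we may assume $\Re t\ge0$. For $A_0-t_0\le\Im t<A_1$, solve $\dot x=i\sqrt{2(U-E)}$ along horizontal lines, starting on the imaginary axis, where $x>0$. By Lemma \ref{lem:hill}, $\arg\dot x\in[\frac\pi4-\alpha,\frac{\pi+\alpha}2]$ as long as $x\in\Sigma$ and $\arg x\ge0$. So $x$ stays in the convex cone $0\le\arg x\le\frac{\pi+\alpha}2$, and $\Im x\ge c\Re t$. Moreover $|\dot x|\le C|x|^{-1/2}$, which gives $|x|^{3/2}\le C|t-iA_1|$. If $t_0$ is small, the solution thus stays in $|x|\le x_0/2$ for $\Re t\le t_0$. These bounds are uniform up to $\Im t=A_1$. So the solution extends analytically across that line for $\Re t>0$.
\end{proof}

\section{The passage near the collision}\label{sec:collision}

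In this section we prove Theorem \ref{thm:jump}. Constants may again depend on $\eps,b,b_0,\nu_2$, so that $d\asymp1$. They are uniform in $\zeta^0\in\mathcal C$. We write $\gamma=\gamma_{\zeta^0}$ and $E^0=E(\zeta^0)$.

We continue $P$ analytically by solving the equations of motion along the paths $\mathcal P_\pm$. The homotopies used in Lemma \ref{lem:hill} show that this gives a single-valued map. It satisfies \eqref{eq:P} when $\sigma$ lies in a compact subset of $\KK\cup(\sigma_*+\Sigma)$, $\La$ is bounded and $\zeta$ is close to $\zeta^0$. We need estimates which remain valid as $x\to0$.

\subsection{The period map}

Let $K_0(I)=-\frac32I^2+\OO(|I|^3+\mu|I|)$ be the solution of \eqref{eq:K} without the term $\mu R$. Then \eqref{eq:K} takes the form $K-K_0=\mu\,k(K,I,\mu)R$, with $k$ analytic and $k(0)=1$. The substitution $\sigma\to\sigma+K_0'(I)(\ell+\pi)$ is canonical. It is the identity at $\ell=-\pi$, and it replaces the Hamiltonian $K$ by $K-K_0$.

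From now on, $F_\pm$ denote the two factors of $|k_1q_1-k_2q_2|^2$ after this substitution, evaluated at $K=K_0$. Their common zero $(\sigma_*,\ell_*)$ depends analytically on $(I,\zeta,\mu)$ in a complex neighborhood of $(0,\zeta^0,0)$. We put
\[
x=\sigma-\sigma_*(I,\zeta,\mu),\qquad\varphi=\ell-\ell_*(I,\zeta,\mu),\qquad\varrho=|x|+|\varphi|.
\]
The paths $\mathcal P_\pm$ move with $\ell_*$, and we join their ends to $\ell=\pm\pi$ by short segments. The change of parameters modifies $F_\pm$ by a small multiple of $\varrho$. So we still have $|F_\pm|\asymp\varrho$ on the paths. Let $V(x,\zeta)=U(\sigma_*(0,\zeta,0)+x,\zeta)$.

\begin{lemma}\label{lem:kick}
There is an analytic function $c(\zeta)$, with $c_0=c(\zeta^0)>0$, such that for small $x\in\Sigma$
\begin{equation}\label{eq:log}
x\,\partial_xV=-c(\zeta)+\OO(|x\log x|).
\end{equation}
If moreover $|x|/\de$ is large and $1\le|\La|^2=\OO(|\log x|)$, the image of $(x,\La,\zeta)$ under $P$ is
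\begin{equation}\label{eq:kick}
x^+=x+\de\La+\OO\Big(\frac{\de^2}{|x|}\Big),\quad
\La^+=\La-\de\,\partial_xV+\OO\Big(\frac{\de^2|\La|}{|x|}+\frac{\de^3}{|x|^3}\Big),\quad
\zeta^+=\zeta+\OO\Big(\frac{\de^2}{|x|}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The functions $F_\pm$ are Lipschitz. So the estimate $|F_\pm|\asymp\varrho$, and hence $R=\OO(1/\varrho)$, persists when $(\sigma,I,\zeta,K)$ moves by a small multiple of $\varrho$. Since $\mu/\varrho^2$ is small, the contraction principle gives there
\[
K-K_0=\mu\,(kR)|_{K=K_0}+\OO(\mu^2/\varrho^3).
\]
By Cauchy estimates, the vector field of the first term is $\OO(\mu/\varrho^2)$, its derivative is $\OO(\mu/\varrho^3)$, and the vector field of the remainder is $\OO(\mu^2/\varrho^4)$. The solution thus exists along the whole path and moves by $\OO(\mu/|x|)\ll|x|$. Up to an error $\OO(\mu^2/|x|^3)$, its total increment is the Hamiltonian vector field of $-2\pi\mu W$ at the initial point, where
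\[
W(x,I,\zeta,\mu)=-\frac1{2\pi}\int(kR)|_{K=K_0}\,d\ell=\OO(|\log x|),\qquad W(x,0,\zeta,0)=V(x,\zeta).
\]

Let $Q(x,\varphi)$ be the product of the linear parts of $F_\pm$. For $\varrho$ small,
\[
\partial_x(F_+F_-)^{-1/2}=\partial_xQ^{-1/2}+\OO(1/\varrho),\qquad x\,\partial_xQ^{-1/2}=-\partial_\varphi\big(\varphi\,Q^{-1/2}\big).
\]
The second identity is homogeneity. At the two ends of a short fixed piece of the path, $\varphi Q^{-1/2}=\pm Q(0,1)^{-1/2}+\OO(|x|)$. The signs are opposite for real parameters and $x>0$, and therefore always, by continuity. It follows that
\[
x\,\partial_xW=-\frac{k}{\pi\sqrt{Q(0,1)}}+\OO(|x\log x|).
\]
For real parameters, $Q(0,1)>0$ is the squared relative speed at the collision. This proves \eqref{eq:log}. It also gives $\partial_xW=\partial_xV+\OO(\de|\La|/|x|)$, by Cauchy estimates in $(I,\mu)$.

Finally, undoing the substitution adds $2\pi K_0'(I^+)=\de\La+\OO(\de^2/|x|)$ to $\sigma$, while $\sigma_*$ changes by $\OO(\mu/|x|)$. Since $I=-\de\La/(6\pi)$ and $12\pi^2\mu=\de^2$, we obtain \eqref{eq:kick}.
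\end{proof}

We now use as coordinates the frozen energy and the frozen time from the collision,
\[
\EE=\frac{\La^2}2+V(x,\zeta),\qquad
\tau=\frac x\La\int_0^1\Big(1+\frac{2\,(V(x,\zeta)-V(\upsilon x,\zeta))}{\La^2}\Big)^{-1/2}d\upsilon .
\]
Here $x\in\Sigma$ is small, $\zeta$ is close to $\zeta^0$, and $\La$ is large with $|\arg\La-\frac\pi2|<\frac\pi8$. By \eqref{eq:log}, $V(x)-V(\upsilon x)$ equals $\log\upsilon$ times a number close to $c_0$. So the fraction in the integrand has positive real part. Therefore $\tau$ is analytic, and
\begin{equation}\label{eq:tau}
\tau=\frac x\La\big(1+\OO(|\La|^{-2})\big),\qquad\La\,\partial_x\tau-\partial_xV\,\partial_\La\tau=1 .
\end{equation}

Fix a small $x_1>0$. Call a point \emph{admissible} if
\[
|x|\le x_1,\quad|\arg x|\le\tfrac\pi2+\tfrac34\alpha,\quad|\zeta-\zeta^0|\le x_1,\quad|\EE-E^0|\le1,\quad\Im\La>0.
\]
At such a point $\La^2=2c(\zeta)\log x+\OO(1)$. If $x_1$ is small, it follows that
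\begin{equation}\label{eq:adm}
|\La|^2\asymp|\log x|\asymp|\log\tau|,\qquad|\arg x-\arg\tau-\tfrac\pi2|\le\tfrac\alpha4 .
\end{equation}
By Lemma \ref{lem:sep}, the point $\gamma(t)$ is admissible for $t$ close to $iA_1$ in the strip, and there $\tau=t-iA_1$.

\begin{lemma}\label{lem:step}
Let $f(\xi)=\frac1\xi-\log(1+\frac1\xi)$. At an admissible point where $M=|\tau|/\de$ is large enough,
\[
\tau^+=\tau+\de+\OO\Big(\frac\de{M|\La|^2}\Big),\quad
\EE^+=\EE+c(\zeta)f\Big(\frac\tau\de\Big)+\OO\Big(\frac1{M^2|\La|^2}\Big),\quad
\zeta^+=\zeta+\OO\Big(\frac\de M\Big).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=M^{-2}|\La|^{-2}\asymp\de^2/|x|^2$. Since $|x||\La|^4=\OO(1)$, formula \eqref{eq:kick} reads
\[
\frac{x^+-x}x=\frac{\de\La}x+\OO(\epsilon),\qquad
\frac{\La^+-\La}\La=-\frac{\de\,\partial_xV}\La+\OO\Big(\frac\epsilon{|\La|^2}\Big),\qquad\zeta^+-\zeta=\OO(\epsilon|x|).
\]
The two main terms are $\OO(1/M)$ and $\OO(1/(M|\La|^2))$.

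Expand $\tau^+-\tau$ to second order. In the Cauchy estimates, the derivatives $\partial_x,\partial_\La,\partial_\zeta$ cost factors $1/|x|$, $1/|\La|$ and $1$. By \eqref{eq:tau}, the main first order terms add up to $\de$. Also $x^2\partial_x^2\tau=\OO(|\tau||\La|^{-2})$, because $x/\La$ is linear in $x$. Hence all the other terms are $\OO(\epsilon|\tau|)$.

In the same way, using $\partial_\zeta V=\OO(|\La|^2)$,
\[
\EE^+-\EE=V(x+\de\La,\zeta)-V(x,\zeta)-\de\La\,\partial_xV(x,\zeta)+\OO(\epsilon).
\]
By \eqref{eq:log} and a Cauchy estimate, $x^2\partial_x^2V=c(\zeta)+\OO(|x\log x|)$. So the right-hand side is $c(\zeta)f(x/(\de\La))+\OO(\epsilon)$. Replacing $x/\La$ by $\tau$ costs $\OO(\epsilon)$, by \eqref{eq:tau}.
\end{proof}

\subsection{Orbits with complex phase}

Put $\LL=\log(1/\de)$. For a complex point $X$ at distance $\OO(\de)$ from $\gamma(-T)$, and for $|\Re s|\le\de\LL^4$ and $0\le\Im s\le A_1+\de\LL^4$, consider
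\[
X_n=P^{N+n}\Psi_0\Phi^sX,\qquad t_n=s+n\de,\qquad-N\le n\le N .
\]
Fix a small $\tau_0>0$ and then a large $\kappa$, and let $n_0=\lfloor\tau_0/\de\rfloor$. By Lemma \ref{lem:sep} and \eqref{eq:P}, $X_n=\gamma(t_n)+\OO(\de)$ for $n\le-n_0$. If $\Im s\le A_1-\tau_0$, this holds for all $n$.

Suppose now that $\Im s\ge A_1-\tau_0$. We claim that, as long as $-n_0\le n\le n_0$ and
\begin{equation}\label{eq:cond}
|\tau_n|\ge\kappa\de,\qquad-\pi-\tfrac\alpha4\le\arg\tau_n\le\tfrac\alpha4,
\end{equation}
the points $X_n$ are admissible, and these points and the next one satisfy
\begin{equation}\label{eq:crude}
\tau_n=t_n-iA_1+\OO(\de\LL),\qquad\EE_n=E^0+\OO(1/\kappa),\qquad\zeta_n=\zeta^0+\OO(\de\LL).
\end{equation}
Indeed, by Lemma \ref{lem:step}, $\Re\tau_n$ increases by at least $\de/2$ at each step. So $\sum\de/|\tau_n|=\OO(\LL)$ and $\sum\de^2/|\tau_n|^2=\OO(1/\kappa)$. Summing the estimates of the lemma gives \eqref{eq:crude}. Each step changes $x$ and $\La$ by a small relative amount. Hence \eqref{eq:adm}--\eqref{eq:crude} keep the next point admissible, provided $\tau_0$ is small.

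If \eqref{eq:cond} holds up to $n_0$, then $X_{n_0}=\gamma(t_{n_0})+\OO(1/\kappa)$. To see this, note that for fixed $\EE$ and $\zeta$ the derivative $d\tau/dx=1/\La$ has almost constant argument, so that $\tau$ is injective on a convex sector around $\arg x=\frac\pi4$ which contains both points. For $\kappa$ large, the rest of the orbit follows $\gamma$ and ends in $\NN_{3r/4}$. Thus $J(\Phi^sX)$ is analytic and bounded. For $|n|\ge n_0$, the function $H_0$ changes by $\OO(\de^2)$ at each step. Therefore
\begin{equation}\label{eq:Jsum}
J(\Phi^sX)=\EE_{n_0}-\EE_{-n_0}+\OO(\de).
\end{equation}

The error $\OO(\de\LL)$ in \eqref{eq:crude} is larger than one period. The next lemma shows that, near the collision, it is essentially a constant shift.

\begin{lemma}\label{lem:shift}
There is $s_*=s_*(X)=iA_1+\OO(\de\LL)$ with the following property. Let $s=s_*+\de\xi$, with $|\xi|\le2\LL^2$ and $\Im\xi\le-2\kappa$. Then \eqref{eq:cond} holds for $|n|\le n_0$, and
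\[
\tau_n/\de=\xi+n+\OO(\log\LL/\LL)\qquad\text{for }|n|\le\LL^5 .
\]
The same holds, with the same $s_*$, if $X$ is moved by at most $\de^2$.
\end{lemma}

\begin{proof}
Let $n_1=\lfloor\LL^5\rfloor$. If $|s-iA_1|\le\de\LL^4$, then \eqref{eq:crude} implies \eqref{eq:cond} for $n\le-n_1$. So $\beta=(\tau_{-n_1}-t_{-n_1}+iA_1)/\de$ is analytic in $(s,X)$ and is $\OO(\LL)$. By Cauchy estimates, $\beta$ varies by $\OO(1/\LL)$ when $s$ ranges over $|s-iA_1|\le3\de\LL^2$ and $X$ moves by $\de^2$. Put $s_*=iA_1-\de\,\beta(iA_1,X)$. This gives the formula for $n=-n_1$.

For $|n|\le n_1$ we have $|\La_n|^2\asymp\LL$, by \eqref{eq:adm}. So, while \eqref{eq:cond} holds, the errors in Lemma \ref{lem:step} change $\tau_n/\de$ by $\OO(\log\LL/\LL)$ in total. Since $\Im\xi\le-2\kappa$, condition \eqref{eq:cond} persists up to $n_1$. For $n>n_1$ it follows again from \eqref{eq:crude}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:jump}}

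Let $X$ be real, $F(s)=J(\Phi^sX)$ and $Y=\Im s_*-2\kappa\de$. Consider the rectangle $|\Re s|\le\de\LL^2$, $0\le\Im s\le Y$. If $\Im(s-s_*)\ge-\de\LL^2$, Lemma \ref{lem:shift} applies. Otherwise, either $\Im s\le A_1-\tau_0$, or \eqref{eq:crude} gives $\Im\tau_n\le-\kappa\de$ and hence \eqref{eq:cond}. So $F$ is analytic and bounded on the rectangle. This remains true when $X$ is moved by $\de^2$ in any complex direction. By \eqref{eq:comm} and a Cauchy estimate in $X$, we get $F(s+\de)-F(s)=\OO(\ee^9)$. Since $F$ is real on the real axis, it extends by reflection, and Lemma \ref{lem:per} applies with $F^-=\overline{F^+}$.

We compute $F^+$ on the segment $s=s_*+\de\xi$, with $\Im\xi=-2\kappa$ and $0\le\Re\xi\le1$. Write \eqref{eq:Jsum} as the sum of the increments in Lemma \ref{lem:step}. The terms with $|n|>\LL^5$ contribute $\OO(\LL^{-5})$. For the others we use Lemma \ref{lem:shift} and $|\La_n|^2\asymp\LL$. This gives
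\[
F(s)=c_0\sum_{n\in\Z}f(\xi+n)+\OO(\log\LL/\LL).
\]
The symmetric sums of $1/(\xi+n)$ converge to $\pi\cot\pi\xi$. The logarithms telescope to $i\pi$, because $\Im\xi<0$. Hence
\[
\sum_{n\in\Z}f(\xi+n)=\pi(\cot\pi\xi-i)=\frac{2\pi i\,e^{-2\pi i\xi}}{1-e^{-2\pi i\xi}},
\]
and $|F^+|=2\pi c_0e^{-4\pi\kappa}(1+o(1))$. The first harmonic of $F$ on the real axis therefore has amplitude
\[
\mathsf a=4\pi c_0\,e^{-2\pi\Im s_*/\de}\,(1+o(1)),\qquad\Im s_*=A_1+\OO(\de\LL).
\]
Since $|A_1-A_0|\le\vt A_0/4$, we have $\ee^{1+\vt}\le\mathsf a\le\ee^{1-\vt}$, and the remainder in Lemma \ref{lem:per} is $\OO(\ee^{2-2\vt})$. The constant $F^0$ is also $\OO(\ee^{2-2\vt})$, by Proposition \ref{prop:upper}. \qed

\appendix

\section{The averaged potential}\label{app:pot}

We prove Proposition \ref{prop:pot}. Constants depend only on $\eta$. We regard $U$, $E$ and $S$ as analytic functions of $(z_1,z_2)$ near $0$. They do not depend on the masses and are invariant under common rotations. In particular, they are even.

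\subsection{The value at the saddle}

Let $\sigma=\pi+\phi$. Then $\tilde q=-q_2$ is a Kepler motion with mean longitude $\lambda_1+\phi$ and eccentricity $-z_2$. Write $q_1=q+p$ and $\tilde q=q-p$, and let $P_k$ be the term of degree $k$ in the Taylor expansion of $1/|q+p|$ in $p$. For a Kepler motion with $a=1$, the squared speed and the inverse distance both have average $1$. Together with Newton's equations, this gives, up to $\OO(|p|^6)$,
\[
\Big\langle\frac1{|q|}+P_2+P_4\Big\rangle=1,\qquad
\langle|\dot p|^2\rangle=-\langle p\cdot\ddot p\rangle=-\langle2P_2+4P_4\rangle,\qquad
U=\Big\langle\frac1{2|q|}\Big\rangle+1-2\langle|\dot p|^2\rangle .
\]
Therefore
\begin{equation}\label{eq:vir}
U=\tfrac32-\tfrac74\langle|\dot p|^2\rangle+\tfrac12\langle P_4\rangle+\OO(\sup|p|^6).
\end{equation}
In particular $E-\frac32=\OO(|z|^2)$, where $z=z_1+z_2$.

A Kepler motion with $a=1$ and Poincar\'e eccentricity $z_1$ has the classical Fourier series $\sum c_ke^{ik\lambda}$, with
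\begin{gather*}
c_0=-\tfrac32z_1+\OO_3,\qquad c_1=1-\tfrac12|z_1|^2+\OO_4,\qquad c_{-1}=\tfrac18z_1^2+\OO_4,\\
c_2=\tfrac12\bar z_1\big(1-\tfrac78|z_1|^2\big)+\OO_5,\qquad c_3=\tfrac38\bar z_1^2+\OO_4 .
\end{gather*}
The other coefficients are $\OO_3$. Here $\OO_k$ stands for terms of degree at least $k$ in the eccentricities. We give $\phi$ degree $2$, since the critical point satisfies $\phi=\OO_2$ by evenness.

Put $\hat z=(z_1-z_2)/2$ and $\hat z\bar z=\xi_1+i\xi_2$. By Parseval's identity, $4\langle|\dot p|^2\rangle=\sum k^2|c_k(z_1)-c_k(-z_2)e^{ik\phi}|^2$. Up to $\OO_6$, the terms are
\begin{align*}
k=1:&\quad\xi_1^2+\phi^2,\qquad\qquad k=-1\text{ and }k=3:\quad\tfrac{41}8(\xi_1^2+\xi_2^2),\\
k=2:&\quad|z|^2-\tfrac74\big(3\xi_1^2+\xi_2^2+\tfrac14|z|^4\big)-4\phi\,\xi_2 .
\end{align*}
To first order, the components of $p$ along and across $q$ are $p_\parallel=-\frac12|z|\cos M$ and $p_\perp=|z|\sin M$, for an angle $M$ which turns uniformly. Hence
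\[
\langle P_4\rangle=\big\langle p_\parallel^4-3p_\parallel^2p_\perp^2+\tfrac38p_\perp^4\big\rangle+\OO_6=\tfrac9{128}|z|^4+\OO_6 .
\]
The critical point of \eqref{eq:vir} is thus $\phi=2\xi_2+\OO_4$, and
\begin{equation}\label{eq:E}
E=\tfrac32-\tfrac7{16}|z|^2+\tfrac1{128}\big(29|z|^4-49\xi_1^2+35\xi_2^2\big)+\OO_6 .
\end{equation}

In the reduced variables, $z=\zeta$, $\hat z=\rho-\frac12(\nu_1-\nu_2)\zeta$ and $\rho^2=\eps^2-\nu|\zeta|^2$. Scale $\zeta=b\zeta'$. By \eqref{eq:param}, $\rho/b$ is analytic and bounded on a fixed complex neighborhood of the disc $|\zeta'|\le1+\eta/4$. There,
\[
b^{-2}\big(E-\tfrac32\big)=-\tfrac7{16}|\zeta'|^2+b^2E_4(\zeta')+\OO(b^4),
\]
where $b^4E_4$ is the quartic part of \eqref{eq:E}. All terms vanish to second order at $\zeta'=0$. This proves the first statement.

Let $\pi B$ be the area enclosed by $\{E=h\}$. To first order in the above perturbation, $h$ is the average of $E$ over the circle $|\zeta|^2=B$. Using $(\nu_1-\nu_2)^2=1-4\nu$, we obtain
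\[
h=\frac32-\Big(\frac7{16}+\frac{7\eps^2}{128}\Big)B+\frac{67+224\nu}{512}B^2+\OO(b^6).
\]
The area is an analytic function of the level near a nondegenerate extremum. So the remainder is uniformly analytic in $B/b^2$, up to and including $B=0$. It follows that
\[
\frac{d^2h}{dB^2}=\frac{67+224\nu}{256}+\OO(e_*^2)>0.
\]
Since $\Pi_0=6\pi^2|dB/dh|$, this proves the second statement.

\subsection{The area of the separatrix}

The quadratic part $U_2$ of $U$ is a Hermitian form in $(z_1,z_2)$. Its mixed terms depend only on the first order expansions of the two motions. Let $g=1/(2\sin\frac\sigma2)$, so that $g''=2g^3-g/4$. With polar coordinates $(r_j,\theta_j)$ and mean anomalies $M_j$, insert $\log r_j=-e_j\cos M_j$ and $\theta_j=\lambda_j+2e_j\sin M_j$ into
\[
|q_1-q_2|^{-1}=(r_1r_2)^{-1/2}\big(2\cosh\log(r_2/r_1)-2\cos(\theta_2-\theta_1)\big)^{-1/2},
\]
and use $p_j=ie^{i\lambda_j}(1+e_je^{iM_j})$. With $\psi'=\varpi_2-\varpi_1$, the mixed part of $U_2$ is
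\[
e_1e_2\Big[\big(\tfrac58g-\tfrac72g^3\big)\cos(\sigma-\psi')+g'\sin(\sigma-\psi')-\cos(2\sigma-\psi')\Big],
\]
in agreement with \cite[(34), (36)]{RP13}. Put $s=\sin\frac\sigma2$. The coefficient of $\Im(\bar z_1z_2)=e_1e_2\sin\psi'$ is $-\beta(s)\cos\frac\sigma2$, where
\[
\beta(s)=\frac5{8s^2}-\frac18+4s-8s^3 .
\]

On the circular separatrix, $\dot\sigma^2=n(s):=5-4s^2-1/s$. This function vanishes at $s_0=(\sqrt2-1)/2$ and at $1$. By \eqref{eq:S}, the coefficient of $\Im(\bar z_1z_2)$ in $S$ is $S_2=4\int_{s_0}^1\beta\,n^{-1/2}ds$. The function $\beta$ changes sign. However, differentiation shows that
\[
\frac\beta{\sqrt n}=\frac{\frac73s+\frac78}{\sqrt n}+\frac d{ds}\Big[\Big(\frac54+\frac23s^2\Big)\sqrt n\Big].
\]
Therefore $S_2>0$.

Write $\zeta=|\zeta|e^{i\psi}$. By \eqref{eq:back}, $\Im(\bar z_1z_2)=\rho|\zeta|\sin\psi$. The forms $|z_j|^2$ and $\Re(\bar z_1z_2)$ are combinations of $\rho^2$, $|\zeta|^2$ and $\rho|\zeta|\cos\psi$. The $\psi$-derivative of a rotation invariant function vanishes where $w=0$ or $z=0$. Hence, for some bounded number $S_1$ which depends on $\nu_2$,
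\[
\partial_\psi S=\rho|\zeta|\big(S_2\cos\psi-S_1\sin\psi+\OO(e_*^2)\big),\qquad\partial_\psi E=\OO(\rho|\zeta|^2e_*).
\]
Since $|d\rho/d|\zeta||=\nu|\zeta|/\rho=\OO(1)$, we also have $\partial_{|\zeta|}S=\OO(e_*)$ and $|\partial_{|\zeta|}E|\asymp|\zeta|$. So, along a level curve of $E$, $d|\zeta|/d\psi=\OO(\rho|\zeta|e_*)$ and
\[
\frac1{\rho|\zeta|}\frac{dS}{d\psi}=S_2\cos\psi-S_1\sin\psi+\OO(e_*^2).
\]
The same bounds hold after one more differentiation in $\psi$. There is therefore a simple zero close to $\arg(S_1+iS_2)$, and it satisfies $\sin\psi\ge c>0$. This is $\zeta_c(h)$.

At this point, $z_2-z_1=-2\rho+(\nu_1-\nu_2)\zeta$ has nonnegative imaginary part. Its modulus is at least $c'(\rho+(\nu_1-\nu_2)|\zeta|)$. If $\nu_2\le\frac14$, this is comparable to $\rho+|\zeta|$. If $\nu_2\ge\frac14$, the same is true, because then $|\zeta|\le\eps/\sqrt\nu=\OO(\rho)$. This proves the third statement. \qed

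\section{The normal form near the saddles}\label{app:nf}

We prove Proposition \ref{prop:nf}. Consider a Hamiltonian $\Hb(X)+F(X,t)$, analytic in $X$, where $F$ is $\de$-periodic with zero mean. Let $\chi=\int_0^tF\,dt'$, so that $\|\chi\|\le\de\|F\|$. Let $\phi^\upsilon$ be the Hamiltonian flow of $\chi(\cdot,t)$. The change of variables $\phi^1$ is $\de$-periodic in $t$, and the new Hamiltonian is
\[
(\Hb+F)\circ\phi^1-\int_0^1F\circ\phi^\upsilon\,d\upsilon=\Hb+F^+ .
\]
Shrink the domain by $d$, and assume $\de\|F\|\ll d^2$. Then $\phi^1$ moves points by at most $C\de\|F\|/d$. By \eqref{eq:sys}, the displacement of $\zeta$ has one more factor $\de$. If $V_{\Hb}$ is the vector field of $\Hb$, Cauchy estimates give
\begin{equation}\label{eq:it}
\|F^+\|\le C\big(\|V_{\Hb}\|+\|F\|/d\big)\frac{\de\|F\|}d .
\end{equation}
We add the mean of $F^+$ to $\Hb$ and repeat.

Two steps with fixed $d$ bring $\HH$ to this form, on a fixed neighborhood of the saddles, with $\Hb=H_0+\OO(\de)$ and $F=\OO(\de^2)$. The frozen vector field vanishes at the saddles. So $\|V_{\Hb}\|\le Cr'$ on $\NN_{2r'}$, for each small fixed $r'$ and all small $\de$, where $C$ does not depend on $r'$.

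Take $d=C_1\de r'$, with $C_1$ large and independent of $r'$. By \eqref{eq:it}, each step at least halves $\|F\|$. In total, these steps change $\Hb$ by $\OO(\de^2)$ and its vector field by $\OO(\de)$, and they move points by $\OO(\de^2)$. So the estimates persist, and we can make $\lfloor1/(C_1\de)\rfloor$ steps between $\NN_{2r'}$ and $\NN_{r'}$. After halving the radius $j$ times, the remainder is at most $2^{-j\lfloor1/(C_1\de)\rfloor}$. For a large $j$, independent of $\de$, this is less than $\ee^{10}$. \qed

\end{document}
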